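\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[The Calabi-Yau equation with H\"older data]{The Calabi-Yau equation on symplectic $4$-manifolds: failure of the a priori estimate for H\"older data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the a priori estimate conjectured by Donaldson for the Calabi-Yau equation on symplectic $4$-manifolds fails when the almost-complex structure is controlled in $C^{1,\alpha}$ and the volume form in $C^\alpha$, for some $\alpha>0$. For data in these classes the equation may have no bounded solution.
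\end{abstract}

\maketitle

\section{Introduction and statement of the result}

By Yau's theorem \cite{Y}, the volume form of a K\"ahler metric on a compact manifold can be prescribed freely within a K\"ahler class. In \cite{D} Donaldson proposed an extension to symplectic geometry. Let $(M,\Omega)$ be a closed symplectic $4$-manifold, $J$ an almost-complex structure tamed by $\Omega$, and $\sigma$ a volume form with $\int_M\sigma=\int_M\Omega^2$. The \emph{Calabi-Yau equation} asks for a closed $J$-compatible form $\omega$ with
\begin{equation}\label{CY}
\omega^2=\sigma,\qquad [\omega]=[\Omega].
\end{equation}
Donaldson conjectured that the solutions satisfy a priori bounds in terms of $\Omega$, $J$ and $\sigma$.

Tosatti, Weinkove and Yau \cite{TWY} showed that it suffices to bound $\sup\abs\omega$, and once this is done a H\"older bound on $\sigma$ gives a H\"older bound on $\omega$ \cite{TWWY}. The conjecture is known for small torsion \cite{W} and under a curvature condition \cite{TWY}. On the Kodaira-Thurston manifold and other torus bundles the equation was solved for $T^2$-invariant data in \cite{TW2,FLSV} and for $S^1$-invariant data in \cite{BFV,TW3}. Further reductions of the problem are given in \cite{TW3,T}. One of its intended applications, that tamed structures admit compatible forms, has recently been announced in \cite{O}.

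All these results are positive. We show that in dimension four solutions can blow up while the volume form stays between two positive bounds, and both it and the Nijenhuis tensor stay bounded in a H\"older norm.

\begin{theorem}\label{thm:1}
There exist a closed symplectic $4$-manifold $(M,\Omega)$, a number $\alpha\in(0,1)$, an almost-complex structure $J$ of class $C^{1,\alpha}$ tamed by $\Omega$, and a positive volume form $\sigma$ of class $C^\alpha$ with $\int_M\sigma=\int_M\Omega^2$, having the following properties.
\begin{enumerate}
\item Outside a compact null set $Z$, the data are smooth and there is a smooth $J$-compatible form $\omega$ with $\omega^2=\sigma$. It is integrable on $M$, it is closed and represents $[\Omega]$ as a current, and $\abs\omega\to\infty$ at $Z$.
\item Let $H^+\subset H^2(M,\R)$ be any maximal positive subspace. No bounded measurable closed form with class in $[\Omega]+H^+$ is $J$-compatible and has volume form $\sigma$.
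\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:2}
On the same manifold there are smooth data $(\Omega_i,J_i,\sigma_i)$ and smooth solutions $\omega_i$ of \eqref{CY} such that:
\begin{enumerate}
\item $\Omega_i$ converges in $C^\infty$, and $\Omega_i$ tames $J_i$ uniformly in $i$;
\item $J_i$ is bounded in $C^{1,\alpha}$ and $\log(\sigma_i/\Omega^2)$ is bounded in $C^\alpha$;
\item $\sup_M\abs{\omega_i}\to\infty$.
\end{enumerate}
\end{theorem}

Thus the Calabi-Yau theorem is false in the Schauder classes of the equation, and the constant in Donaldson's estimate cannot depend only on the norms in Theorem~\ref{thm:2}. We do \emph{not} settle the conjecture in its original form, in which all derivatives of the data are controlled.

The set $Z$ is a lamination by $J$-holomorphic curves along which $\omega$ degenerates, as in the local examples of Pogorelov \cite{P} and B\l ocki \cite{B}. Taming forbids this along a closed curve. Our leaves are instead trees of pairs of pants, modelled on Hirsch's foliation \cite{H}, and their transversal accumulates on a thin Cantor set. The holonomy contracts one normal direction and expands the other.

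In Section~\ref{sec:2} we describe the model. Forms invariant in the expanding direction are governed there by a linear equation, in the spirit of the Gibbons-Hawking ansatz \cite{GH}. In Section~\ref{sec:3} we build $\omega$ from a family of solutions of this equation. In Section~\ref{sec:4} we show that the errors decay like a power of the distance from $Z$, so that they can be absorbed into $J$ and $\sigma$. Sections~\ref{sec:5} and~\ref{sec:6} close up the manifold and conclude.

\section{Reduction to a single elliptic equation}\label{sec:2}

\subsection{The ansatz}
Consider a Riemann surface with a positive function $k$ and an area form $\upsilon$. We use the Hodge star with $*dx=dy$. On the product with $\R^2$, with coordinates $(z,p,q)$, let $J_0$ be the almost-complex structure whose $(1,0)$-forms are spanned by $dz$ and $k\,dp+i\,dq$. Put $\sigma_0=2\upsilon\wedge dp\wedge dq$. A graph over the surface is $J_0$-holomorphic if and only if $dq=k*dp$. Directions along the surface are called \emph{horizontal}, and $\partial_p,\partial_q$ \emph{vertical}.

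Let $P(z,\mu,q)$ be a function with $\rho:=P_\mu>0$, and let $\beta(z,\mu,q)$ be a family of $1$-forms on the surface. Write $D$ for the differential in $z$ at fixed $(\mu,q)$. The relation $p=P$ defines $\mu$ as a function of $(z,p,q)$, and we set $\omega=d(\mu\,dq+\beta)$.

\begin{proposition}\label{pro:1}
Let $\Xi=\beta_\mu+k*DP$ and $E=\beta_q-\rho^{-1}P_q\beta_\mu$. Then
\begin{align}
\rho\,\omega&=(dp-DP)\wedge(dq-k*DP)+\rho\,D\beta+(dp-DP)\wedge\Xi+\rho\,dq\wedge E,\label{om}\\
\omega^2&=2\rho^{-1}(D\beta-\beta_\mu\wedge\beta_q)\wedge dp\wedge dq.\label{vol}
\end{align}
The first two terms in \eqref{om} are $J_0$-invariant.
\end{proposition}
\begin{proof}
We have $\omega=d\mu\wedge(dq+\beta_\mu)+dq\wedge\beta_q+D\beta$ and $\rho\,d\mu=dp-DP-P_q\,dq$, which give both formulas. The form $k(dp-DP)+i(dq-k*DP)$ has type $(1,0)$.
\end{proof}

If nothing depends on $q$, then $\omega$ solves the Calabi-Yau equation for $(J_0,\sigma_0)$ when $\beta_\mu=-k*DP$ and $D\beta=\rho\upsilon$. The integrability condition is the linear equation
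\begin{equation}\label{lin}
D(k*DP)+P_{\mu\mu}\,\upsilon=0.
\end{equation}
Note that $E$ and $\beta_\mu\wedge\beta_q$ are unchanged when $\mu$ is translated by a function of $q$.

\subsection{The model}
Put $s=4^{-5/6}$ and $T=(n+2)/(1-2s)$, where $n$ is an integer. Divide $[-T,T]$ into $n+4$ consecutive intervals. The second and the last but one are \emph{exceptional} and have length $2sT$. The others have length $2$ and midpoints $m_1,\dots,m_{n+2}$. The exceptional intervals are the images of $[-T,T]$ under $m\mapsto sm\pm m_0$, where $m_0=n+sT$. Set
\[
V=\frac{m_0^2}{1-s^2},\qquad L=V-\frac1{n+2}\sum_{i=1}^{n+2}m_i^2 .
\]
Then $L\ge\frac23n^2-O(n)$. We fix $n$ so large that Lemma~\ref{lem:B} below applies.

Next let $a$ be a large number and $\lambda=2^{2-a}$. Divide $[-1,1]$ in the same pattern, with exceptional intervals of length $2\lambda$ and the others of equal length $2l$. The exceptional intervals are the images of $[-1,1]$ under maps $F_\pm(p)=\lambda p\pm p_0$. The others, with midpoints $p_1,\dots,p_{n+2}$, are the \emph{cells of generation $0$}. Their images under $j$-fold compositions of the $F_\pm$ are the cells of generation $j$.

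The cells fill $[-1,1]$ up to a null set. Each endpoint of a cell, other than $\pm1$, is shared with a cell whose generation differs by at most one. To a cell $I$ of generation $j$ corresponds an interval $[m_I-s^j,m_I+s^j]\subset[-T,T]$. Let $\cA$ be the closure of the set of midpoints of all cells.

Let $S$ be a pair of pants which doubly covers a flat cylinder with one branch point. It carries a harmonic function $y$, equal to $2$ on one boundary circle $c_0$ and to $1$ on the other two circles $c_\pm$. Near $\partial S$ we have holomorphic coordinates $z=x+iy$, and $z\mapsto2z$ identifies $c_\pm$ with $c_0$. We extend $S$ by collars. Put $k=y^a$ and choose $\upsilon$ with $(2z)^*\upsilon=\upsilon/4\lambda$ near $c_\pm$. The maps
\[
G_\pm(z,p,q)=(2z,F_\pm(p),4q)
\]
preserve $J_0$ and $\sigma_0$. A \emph{block} is obtained from $S\times(-1,1)\times\R$ by gluing the boundary over $c_\pm$ into the boundary over $c_0$ by $G_\pm$.

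Take two blocks. The \emph{neck} is the product of a small square with a compact connected Riemann surface $\Sigma$ having $2(n+2)$ boundary circles. Each circle has a collar $2\le y\le3$ continuing $S$ across $c_0$. Half of the circles are attached to the first block by $(p,q)\mapsto(p_i+p,q)$, and half to the second by $(p,q)\mapsto(p_i+b_1q,-b_2p)$, for $i=1,\dots,n+2$. We choose $k$ and $\upsilon$ on $\Sigma$ so that $J_0$ and $\sigma_0$ extend, in the same way on all collars attached to the same block. The surface $\Sigma$, the function $k$ on it and the constants $b_1,b_2>0$ are specified in Section~\ref{sec:5}. The total area of $\Sigma$ may be taken as large as we like.

Deleting the unglued boundary gives an open $4$-manifold. It contains the compact set $Z$ formed by the two copies of $S\times\cA\times\{0\}$ and by $\Sigma\times\{0\}$. We work near $Z$, and denote by $\delta$ the distance from $Z$.

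For real $b$ we have
\begin{equation}\label{super}
D(y^{\pm a}*Dy^b)=b(b-1\pm a)\,y^{b-2\pm a}\,Dy\wedge*Dy .
\end{equation}
When this has a sign, a small perturbation of $y^b$ near the critical points of $y$ makes the sign strict everywhere. We call this a \emph{corrected} power of $y$.

\begin{lemma}\label{lem:tame}
Near $Z$ there is a smooth exact form $\omega_0$ taming $J_0$, which along $Z$ is the sum of a positive horizontal and a positive vertical form.
\end{lemma}
\begin{proof}
The form $-*Dy/y$ is invariant under $G_\pm$, and its differential is positive after a small correction. Its integral over $\partial\Sigma$ is positive, so it extends to $\Sigma$ with positive differential. Add to it the local forms $-q\,dp$, patched by a partition of unity. These vanish on $Z$, so the derivatives of the partition do not contribute there.
\end{proof}

\section{Construction of the singular solution}\label{sec:3}

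\subsection{The profile}
\begin{lemma}\label{lem:B}
If $L$ is large, there is a positive function $B$ on $\R^2\setminus0$, even in each variable, symmetric and homogeneous of degree $-7/6$, such that
\begin{equation}\label{neck}
\frac1B=\abs q^{7/6}\Bigl(1-\frac{m(p,q)^2}L\Bigr)+\abs p^{7/6}\Bigl(1-\frac{m(q,p)^2}L\Bigr),\quad
m(p,q)=\frac{\int_0^pB(p',q)\,dp'}{\int_0^\infty B(p',q)\,dp'}.
\end{equation}
It is smooth off the axes. For $\abs q\le\abs p$ we have $B=\abs p^{-7/6}(1+O(\abs{q/p}^{7/6}))$, and the error bound persists under $p\partial_p$ and $q\partial_q$.
\end{lemma}
\begin{proof}
Regard $m$ as a continuous function $[0,\infty]\to[0,1]$ of $\xi=p/q$. The first formula defines $B$ from $m$, and the second defines a new $m$. A change of size $\eta$ in $m$ changes $\log B$, and hence the new $m$, by $O(\eta/L)$. So we have a contraction. At the fixed point, induction on $i\ge1$ gives $(\xi\partial_\xi)^im=O(\min(\xi,\xi^{-1/6}))$, and the rest follows.
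\end{proof}

We regard $B\,dp\wedge dq$ as a form on the neck. In the coordinates of a block, centred at $p_i$, we again call its coefficient $B$. From now on $t=\abs q$. Put
\[
\mu_0(p,t)=\int_0^pB(p',t)\,dp',\qquad h(t)=\mu_0(\infty,t)=h_0t^{-1/6}.
\]
Let $\Theta$ be smooth, odd and nondecreasing, with $\Theta(p)=p$ for $\abs p\le l/2$ and $\Theta(p)=l$ for $p\ge2l$. Define $u(\mu,t)$ by $u(\mu_0(p,t),t)=\Theta(p)$ for $\abs\mu<h$, and by $u=\pm l$ for $\pm\mu\ge h$.

Let $\nu=h-\mu$. Then $u=l$ for small $\nu$. By Lemma~\ref{lem:B}, for $C\le\nu\le3h/2$,
\begin{equation}\label{prof}
\abs u+t\asymp\nu^{-6},\quad u_\mu\asymp\nu^{-7},\quad \abs{u_{\mu\mu}}\lesssim\nu^{-8},\quad\abs{u_t}\lesssim t^{1/6}\nu,\quad\abs{u_{t\mu}}\lesssim t^{1/6},
\end{equation}
where $t$-derivatives are taken at fixed $\nu$. The upper bounds also hold for $0<\nu\le C$. For $\nu\le h/2$ they persist under $t\partial_t$ at fixed $\nu$. For $\abs\mu\le h/2$ we have $u=tU(\mu/h)$ with $U\in C^2$, and they persist under $t\partial_t$ at fixed $\mu$.

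\subsection{A Poisson kernel}
Write $\jp\mu=(1+\mu^2)^{1/2}$.

\begin{lemma}\label{lem:K}
For each word $w$ in the symbols $\pm$ there is a positive solution $K_w(z,\mu)$ of \eqref{lin} on $S\times\R$, even in $\mu$, with $\int K_w\,d\mu=1$ and
\[
K_w(z,\mu)=\tfrac14K_{w\pm}(2z,\mu/4)\qquad\text{near }c_\pm.
\]
Uniformly in $w$, each derivative of $K_w$ is $O(\jp\mu^{-a/3})$, and $K_w$ is bounded below on compact sets. The kernel $K_\emptyset$ extends to the collar $2\le y<3$.
\end{lemma}
\begin{proof}
Glue copies of $S$ into a rooted binary tree indexed by words, and add the collar $2\le y\le3$ to the root. On a copy of depth $j$, replace $y$ by $2^{-j}y$ and $\upsilon$ by $(4\lambda)^j\upsilon$, and keep $k=y^a$. The operator $\mathcal L=\upsilon^{-1}D(k*D\,\cdot\,)$ is then globally defined, and at depth $j$ it is $16^{-j}$ times the operator of $S$.

Let $\tau$ be the time at which the $\mathcal L$-diffusion hits $y=3$. For $0<4i<a-1$ the corrected powers $v_i\asymp y^{-4i}$ satisfy $\mathcal Lv_i\le-cv_{i-1}$ by \eqref{super}, where $v_0=1$. Hence $\mathbb E\,\tau^i\lesssim16^{ij}$ when the diffusion starts at depth $j$.

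For $z$ in the copy $w$, let $K_w(z,\cdot)$ be the law of $4^{-j}\sqrt{2\tau}$ times an independent standard Gaussian. It solves \eqref{lin} and has uniformly bounded moments of order $2i$. Interior estimates and the Harnack inequality give the remaining assertions.
\end{proof}

Since $DK_w$ has vanishing moments of orders $0$ and $1$, there is a family of $1$-forms $R_w$ with $\partial_\mu^2R_w=-k*DK_w$ whose derivatives are $O(\jp\mu^{2-a/3})$. By \eqref{lin}, $DR_w=K_w\upsilon$.

\subsection{The form on the blocks}
Let $I$ be a cell of generation $j$, obtained by applying the maps $F_\pm$ in the order given by $w$. With $\star$ denoting convolution in $\mu$, put
\[
u_I=\lambda^ju\bigl(4^j(\mu-m_Ih(t)),4^{-j}t\bigr),\qquad P_I=K_w\star u_I,\qquad\beta_I=R_w\star\partial_\mu u_I .
\]
Then $\partial_\mu\beta_I=-k*DP_I$ and $D\beta_I=\partial_\mu P_I\,\upsilon$. The function $u_I$ equals $\pm\lambda^jl$ outside $h(t)[m_I-s^j,m_I+s^j]$, which we call the \emph{plateau} of $I$.

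We add one more term, which keeps $\rho$ above a power of $t$. Let $g=y^{1-a}/(a-1)$, $\varphi=*Dy=-k*Dg$, and $e=e_0t^{3/2}$, with $e_0>0$ to be chosen. Fix the following objects on $S$.
\begin{itemize}
\item A function $f$, equal to $0$ near $c_0$ and to $\pm(m_0/s)g$ near $c_\pm$.
\item A closed form $\zeta$, equal to $0$ near $c_0$ and to $\pm(m_0/s)\varphi$ near $c_\pm$. Adding the differential of a function that is locally constant near $\partial S$, we arrange $\int_S\varphi\wedge\zeta=0$.
\item A form $\zeta_1$ with $D\zeta_1=g\upsilon$ and $\zeta_1=8(2z)^*\zeta_1$ near $c_\pm$. Stokes' theorem only fixes its period on $c_0$.
\item A form $\zeta_2$, supported in the interior, with $D\zeta_2=\varphi\wedge\zeta$.
\end{itemize}
Set
\[
P_e=e\,(g\mu+hf),\qquad\beta_*=e\bigl(\tfrac12(\mu^2-Vh^2)\varphi+h\mu\zeta\bigr),\qquad\beta_e=\beta_*+e\zeta_1+\kappa\zeta_2,
\]
where $\kappa(\mu,q)$ is defined by $\partial_\mu\beta_*\wedge\partial_q\beta_*=\kappa\,\varphi\wedge\zeta$. Finally let
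\[
P=P_e+\sum_IP_I,\qquad\beta=\beta_e+\sum_I\beta_I .
\]
The series converge with all derivatives for $t>0$. Indeed, $\mu$-derivatives can be put on the kernels, and the endpoints and midpoints of the plateaus move with speed $O(t^{-7/6})$. So the derivatives of order $i$ of a term of generation $j$ are $O(\lambda^jt^{-7i/6})$.

We modify these sums near $c_0$. Over each of the $n+4$ intervals into which $h(t)[-T,T]$ is divided, we keep the cells whose plateaus lie in that interval. For every other cell we multiply $\beta_I$, and the difference between $P_I$ and its limiting value $\pm\lambda^jl$, by a function of $y$ which vanishes near $y=2$ and equals $1$ outside a thin collar. These limiting values add up to the midpoint of the corresponding subinterval of $[-1,1]$.

Now $P$ and $\beta$ respect the gluing. Near $c_\pm$, under
\[
(z,\mu,t)\longmapsto\bigl(2z,\tfrac14(\mu\pm m_0h/s),4t\bigr),
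\]
$P$ pulls back to $F_\pm\circ P$ and $\beta$ pulls back to $\beta$. For the cell terms this follows from Lemma~\ref{lem:K} and $h(4t)=h(t)/4s$. For $P_e$ and $\beta_e$ it follows from $e(4t)=8e(t)$, $g(2z)=\frac\lambda2g(z)$, $(2z)^*\varphi=2\varphi$ and $V-m_0^2=s^2V$. Hence $\omega=d(\mu\,dq+\beta)$ is well defined on each block, near $Z$ and for $q\ne0$.

\subsection{The form on the neck}
The formulas extend to the collar of the neck attached at $p_i$, where only $P_e,\beta_e$ and one cell of generation $0$ remain. There we put $v=\mu-m_ih-\mu_0$ and
\[
\beta^\flat=\frac1B\int R_\emptyset\,d\mu+\frac e2\bigl((\mu_0+m_ih)^2-Vh^2\bigr)\varphi,
\]
so that $D\beta^\flat=\upsilon/B$. Since $\varphi=-dx$ and $\sum_{i\geq1} m_i=0$, the integrals of $\beta^\flat$ over the circles of $\partial\Sigma$ attached to the first block add up to
\[
C_1B^{-1}+C_2e_0\abs q^{7/6}\bigl(L-m(p,q)^2\bigr),\qquad C_2>0.
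\]
The second block gives a similar expression with $p$ and $q$ exchanged. Take the area of $\Sigma$ large. By \eqref{neck}, we can then choose the two constants $e_0>0$ so that
\[
\int_{\partial\Sigma}\beta^\flat=\int_\Sigma\upsilon/B\qquad\text{for all }(p,q)\neq0.
\]

Consequently $\beta^\flat$ extends to a family of $1$-forms on $\Sigma$ with $D\beta^\flat=\upsilon/B$. We take the extension to be a finite linear combination of fixed forms, with the coefficient functions that occur on the collars. These functions are $C^1$ off the origin and homogeneous of degree $7/6$, and their first derivatives stay bounded by $O(\abs{(p,q)}^{1/6})$ under $p\partial_p$ and $q\partial_q$. On the neck we define
\begin{equation}\label{omneck}
\omega=B\,dp\wedge dq+d\Bigl(\beta^\flat+\sum_{\text{collars}}\chi(y)\,(v\,dq+\beta-\beta^\flat)\Bigr),
\end{equation}
where $\chi=1$ near $y=2$ and $\chi=0$ for $y\ge5/2$, and each term of the sum is written in the coordinates of its block. This agrees with $d(\mu\,dq+\beta)$ where $\chi=1$.

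\section{Estimates}\label{sec:4}

In this section $c>0$ denotes small constants independent of $a$. The letter $\varepsilon$ denotes positive numbers which can be made as small as we like by taking $a$ large. Implied constants may depend on $a$. We use derivatives of order at most $10$.

\subsection{Estimates on the blocks}
Let $j_*$ be the largest integer with $\lambda^{j_*}\ge t^{100}$. Plateaus of generation at most $j_*+1$ have length at least $t^{-1/7}$.

Suppose that $\mu$ lies in a plateau of generation $j\le j_*$, at distance $\nu\lesssim t^{-1/6}$ from the nearer endpoint. We use $(z,\nu,t)$ as coordinates, and put $\varrho=\lambda^j\jp\nu^{-7}$. We write $\Gamma$ for factors $4^{Cj}$ with $C$ independent of $a$; thus $\Gamma\lesssim t^{-\varepsilon}$.

Only the two cells meeting at that endpoint matter. Any other cell either has generation greater than $j_*$ or has its plateau at distance $\gtrsim t^{-1/7}$. By Lemma~\ref{lem:K}, the sum of their terms is constant up to $O(t^{50})$, with derivatives. If $\mu$ lies in no plateau of generation at most $j_*$, the same holds for the sum over all cells. In that case we read $\lambda^j=0$ and $\Gamma=1$ below.

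Let $P'=P-P_e$ and $\beta'=\beta-\beta_e$. Convolving \eqref{prof} with the kernels gives, up to $O(t^{50})$,
\begin{equation}\label{cells}
\begin{gathered}
\Gamma^{-1}\varrho\lesssim P'_\mu\lesssim\Gamma\varrho,\qquad
\abs{P'_{\mu\mu}}+\abs{DP'}+\abs{\beta'_\mu}\lesssim\Gamma\varrho/\jp\nu,\\
\abs{P'_t}\lesssim\Gamma\lambda^jt^{1/6}\jp\nu,\qquad
\abs{P'_{\mu t}}+\abs{DP'_t}+\abs{\beta'_t}\lesssim\Gamma\lambda^jt^{1/6}.
\end{gathered}
\end{equation}
For $DP'$ we use $k*DP_I=-R_w\star\partial_\mu^2u_I$. Since $\abs\mu\lesssim t^{-1/6}$, we also have
\begin{equation}\label{exit}
\partial_\mu P_e\asymp t^{3/2},\quad\abs{DP_e}+\abs{\partial_\mu\beta_e}\lesssim t^{4/3},\quad\abs{\partial_tP_e}\lesssim t^{1/3},\quad\abs{\partial_t\beta_e}\lesssim t^{1/6}.
\end{equation}
Moreover $\abs\kappa\lesssim t^{3/2}$ and $\abs{\kappa_\mu}\lesssim t^{5/3}$. In particular $\rho$ equals $\varrho+t^{3/2}$ up to a factor $\Gamma$.

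The upper bounds persist under horizontal derivatives at fixed $\nu$, under $\partial_\nu$ and under $t\partial_t$. In the middle half of a plateau, $t\partial_t$ must be replaced by $t^{7/6}\partial_t$, because the midpoint moves relative to the endpoint.

The $t$-derivative of $\rho$ at fixed $p$ is $\rho_t-\rho^{-1}P_t\rho_\mu=O(\Gamma t^{1/6})$. Hence $\rho$ has a limit $\rho_0(z,p)$ as $t\to0$, and
\begin{equation}\label{rho0}
\abs{\rho-\rho_0}\lesssim t^{8/7}.
\end{equation}
If $p\in\cA$, then $\rho_0=0$. Otherwise $\nu$ has a finite limit, and only the two cells whose midpoints enclose $p$ survive in the limit; beyond the extreme points of $\cA$ there is only one. By \eqref{prof}, up to factors $\Gamma$ we then have $\dist(p,\cA)\approx\lambda^j\jp\nu^{-6}$ and $\rho_0\approx\lambda^j\jp\nu^{-7}$. Therefore
\[
\dist(p,\cA)^{7/6+\varepsilon}\lesssim\rho_0\lesssim\dist(p,\cA)^{1-\varepsilon}.
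\]
Treating separately $t\ge\delta^{4/3}$ and $t\le\delta^{4/3}$, we obtain
\begin{equation}\label{size}
\delta^2\lesssim\rho\lesssim\delta^{1-\varepsilon},\qquad\Gamma\lesssim\delta^{-\varepsilon},\qquad\abs{DP}\lesssim\Gamma\rho+t^{4/3}\lesssim\delta^{1-\varepsilon}.
\end{equation}

Near $c_0$, the upper bound on $\rho$ forces $\mu$ to be at distance $\gtrsim\delta^{-1/14}$ from the ends of the $n+4$ intervals. So the modification made there changes $P$ and $\beta$ by $O(\delta^{50})$, with derivatives.

We can now estimate the errors in Proposition~\ref{pro:1}. First,
\begin{equation}\label{errors}
\abs E\lesssim\Gamma t^{1/6},\qquad\Xi=\Xi_0+O(\rho\,\delta^{1/7}),\qquad\Xi_0=eh\,(\zeta+k*Df).
\end{equation}
Here $\Xi_0$ is $t^{4/3}$ times a fixed form on $S$. The bound on $E$ follows from $\abs{P_t}\abs{\beta_\mu}\lesssim\Gamma t^{1/6}\rho$. The least obvious product is $\lambda^jt^{3/2}\jp\nu$, which is $\lesssim t^{1/6}\varrho$ because $\jp\nu^8\lesssim t^{-4/3}$.

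Next, the term $\kappa D\zeta_2$ of $D\beta$ cancels $\partial_\mu\beta_*\wedge\partial_q\beta_*$. The rest of $\beta_\mu\wedge\beta_q$ is at most $\Gamma(\varrho t^{1/6}+\lambda^jt^{3/2}+t^{11/6})\lesssim\Gamma t^{1/6}\rho$. So \eqref{vol} gives
\begin{equation}\label{volerr}
\omega^2=\bigl(1+O(\delta^{1/7})\bigr)\sigma_0.
\end{equation}

Consider now the region $t\gtrsim\rho_0$. There $\rho\lesssim t$ by \eqref{rho0}, and $\rho\lesssim\Gamma t^{7/6}$ in the middle half of a plateau. Thus all bounds persist under $\rho\partial_t$, up to factors $\Gamma$. In the coordinates $(z,p,q)$ the derivatives are, up to signs,
\[
\rho^{-1}\partial_\nu,\qquad\partial_t-\rho^{-1}P_t\,\partial_\nu,\qquad D-\rho^{-1}DP\,\partial_\nu ,
\]
and $\abs{P_t}\lesssim\Gamma$. So a vertical derivative costs at most $\delta^{-\varepsilon}/\rho$, and a horizontal one at most $\delta^{1-\varepsilon}/\rho$. The form $DP$ does better. Since $\abs{\partial_\nu DP}\lesssim\Gamma\rho$ and $\abs{DP_t}\lesssim1$, its vertical derivatives are $O(\delta^{-\varepsilon})$ and its horizontal derivatives are $O(\delta^{1-\varepsilon})$.

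From \eqref{om}, \eqref{errors} and \eqref{volerr} we conclude that in this region $\omega$ has the following properties.
\begin{enumerate}
\item[(A)] $\rho\omega-dp\wedge dq$ and its horizontal derivatives are $O(\delta^{1-\varepsilon})$. Its vertical derivatives are $O(\delta^{-\varepsilon})$.
\item[(B)] The $J_0$-anti-invariant part of $\rho\omega$ and its horizontal derivatives are $O(\delta^{1+c})$. Its vertical derivatives are $O(\delta^c)$.
\item[(C)] $\omega^2/\sigma_0=1+O(\delta^c)$. The first two derivatives of $\rho\omega$ and of $\omega^2/\sigma_0$ are $O(\delta^{-C})$.
\end{enumerate}
In general $\rho$ denotes the reciprocal of the coefficient of $dp\wedge dq$ in $\omega$.

\subsection{Estimates on the neck}
Here $\delta\asymp\abs{(p,q)}$, and on the collars $\nu\asymp\delta^{-1/6}$ and $\Gamma=1$. As $K_\emptyset$ is even, \eqref{prof} gives $K_\emptyset\star u=u+O(\delta^{4/3})$, and the same holds for $u_\mu$. Also $P_e=O(\delta^{4/3})$ and $u_\mu\asymp\delta^{7/6}$. Hence
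\[
v=O(\delta^{1/6}),\qquad\rho=B^{-1}+O(\delta^{4/3}),\qquad\beta-\beta^\flat=O(\delta^{4/3}).
\]
At fixed $p$, the horizontal differential of $v$ is $-DP/\rho=O(\delta^{1/6})$, and that of $\beta$ is $\rho\upsilon+O(\delta^{3/2})$. The vertical derivatives of $\beta$ are $\beta_\mu/\rho$ and $E$. They are $O(\delta^{1/6})$, as are those of $\beta^\flat$. So \eqref{omneck} gives
\begin{equation}\label{neckest}
\omega=B\bigl(1+O(\delta^{1/6})\bigr)dp\wedge dq+B^{-1}\bigl(1+O(\delta^{1/6})\bigr)\upsilon+O(\delta^{1/6}),
\end{equation}
where the last term contains only mixed components.

Near a given point, freeze $\rho$ and consider the form $\omega/\rho$ in the coordinates $(z,p/\rho,q/\rho)$. We call these quantities \emph{rescaled}. By Lemma~\ref{lem:B}, \eqref{cells} and \eqref{exit}, the rescaled coefficients have bounded derivatives at rescaled distance $\gtrsim1$ from the axes. Closer to the axis $q=0$ this remains true with $q\partial_q$ in place of $\partial_q$, and similarly for $p=0$.

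We shall use the elementary interpolation inequality in the following form: a function which is $O(\delta^c)$, and whose second derivatives are $O(\delta^{-\varepsilon})$, has first derivatives $O(\delta^{c/3})$. Together with \eqref{neckest}, it gives (A)--(C) on the neck at distance $\gtrsim\rho$ from the axes.

\subsection{Smoothing}
Let $Y$ consist of the hypersurfaces $\{q=0\}$ of the two blocks. Each is continued through the neck into the collars of the other block, up to the region where $\chi=1$. Off $Z$, the form $\omega$ extends continuously across $Y$ and is smooth outside $Y$. Its restriction to points of $Y$ is smooth along $Y$.

Work in a chart in which $Y=\{q=0\}$, and let $\rho_0$ be the value of $\rho$ on $Y$. In the region $\abs q\lesssim\rho_0$ the rescaled form has these properties.
\begin{enumerate}
\item[(a)] Its coefficients, and their derivatives along $Y$ and by $q\partial_q$, are $O(\delta^{-\varepsilon})$.
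\item[(b)] Its anti-invariant part and $\omega^2/\sigma_0-1$ are $O(\delta^c)$.
\item[(c)] $\iota_{\partial_q}\omega-(\iota_{\partial_q}\omega)|_{q=0}=O(\delta^c)$.
\end{enumerate}
On the neck this was shown above. On a block, \eqref{rho0} gives $\rho=\rho_0(1+O(\rho_0^{1/7}))$. So we are outside the middle half of the plateau, $\abs{DP}\lesssim\Gamma\rho$, and $\Xi_0=O(\rho^{4/3})$. Then (a) and (b) follow from \eqref{cells}--\eqref{volerr}. For (c), we have $\iota_{\partial_q}\omega=-\rho^{-1}(dp-DP)+E$. The $t$-derivative of $DP$ at fixed $p$ is $DP_t-\rho^{-1}P_tD\rho=O(\Gamma t^{1/6})$, so $DP$ differs from its limit by $O(t^{8/7})$.

Define
\[
\gamma=\int_0^q\bigl(\iota_{\partial_q}\omega-(\iota_{\partial_q}\omega)|_{q=0}\bigr)\,dq .
\]
This $1$-form is independent of the chart. The form $\omega-d\gamma$ is affine in $q$, hence smooth. By (a), (c) and interpolation, the rescaled $\gamma$ and $d\gamma$ are $O(\delta^c)$.

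The ratio $q/\rho_0$ changes by constant factors between charts, so it becomes globally defined up to sign after multiplication by a positive function of $z$. Let $\chi_Y$ be an even cut-off function of this ratio, equal to $1$ near $0$. Near the edge of $Y$, where $\omega$ is already smooth with bounded rescaled derivatives, we also cut it off in $z$. We replace $\omega$ by $\omega-d(\chi_Y\gamma)$.

The new form is smooth off $Z$. In the region $\abs q\lesssim\rho_0$ it still satisfies (b), and all its rescaled derivatives are $O(\delta^{-\varepsilon})$. By interpolation, (A)--(C) now hold everywhere near $Z$.

\subsection{H\"older regularity of the data}
We recall some linear algebra in dimension four. If $\omega_0$ tames $J_0$, then $\omega_0$ and the $J_0$-anti-invariant forms span the self-dual forms of a unique conformal metric. Suppose $\omega^2>0$ and $\omega\wedge\omega_0>0$. The self-dual part of $\omega$ determines an orthogonal almost-complex structure $J$. It is compatible with $\omega$ and tamed by $\omega_0$. It depends smoothly on the ray of $\omega$, and it equals $J_0$ when $\omega$ is $J_0$-invariant. We apply this with the form $\omega_0$ of Lemma~\ref{lem:tame}, which is possible by (A) and (C).

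\begin{proposition}\label{pro:2}
There are a neighbourhood $U$ of $Z$ and $\alpha>0$ with the following properties.
\begin{enumerate}
\item $J$ extends to $U$ as a $C^{1,\alpha}$ structure, and $\omega^2$ extends as a positive $C^\alpha$ volume form.
\item $J-J_0$ and its horizontal derivatives are $O(\delta^{1+c})$, and its vertical derivatives are $O(\delta^c)$.
\item $\omega$ is integrable and $\abs\omega\to\infty$ at $Z$. Its components other than the purely vertical one are $O(\abs q^{-1/5})$.
\item On $U\setminus Z$ we have $\omega=d\vartheta$ as currents, where $\vartheta$ has bounded horizontal components and vertical components $O(\abs q^{-1/6})$.
\end{enumerate}
Near either block, $q$ denotes the coordinate of that block.
\end{proposition}
\begin{proof}
Assertion (2) follows from (A) and (B). A function which is $O(\delta^c)$ and has gradient $O(\delta^{-C})$ is H\"older continuous. Applying this to $\nabla(J-J_0)$ and to $\omega^2/\sigma_0-1$ gives (1). Assertion (3) follows from \eqref{om}, \eqref{size}, \eqref{neckest} and $\int\rho^{-1}dp=\int d\mu\lesssim t^{-1/6}$.

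For (4), use the primitive $\mu\,dq+\beta$ on the blocks. On the neck use \eqref{omneck} and the primitive $\frac65B(p\,dq-q\,dp)$ of $B\,dp\wedge dq$. On the overlaps these differ by differentials of functions homogeneous of degree $5/6$ and bounded by $Ct^{5/6}$. There are no triple overlaps, so a cut-off in $z$ patches them. Finally subtract the bounded form $\chi_Y\gamma$.
\end{proof}

\section{A convex neighbourhood of $Z$}\label{sec:5}

\begin{proposition}\label{pro:3}
For a suitable choice of the neck, $Z$ has a compact neighbourhood $N\subset U$ with smooth strictly $J$-convex boundary.
\end{proposition}
\begin{proof}
Let $\delta_0$ be small and dilate the vertical coordinates by $1/\delta_0$. This preserves $J_0$. By Proposition~\ref{pro:2}(2), on the region $\delta\lesssim\delta_0$ the dilated $J$ converges to $J_0$ in $C^1$ as $\delta_0\to0$. So it suffices to find defining functions whose $C^2$ norms and $J_0$-Levi forms are controlled uniformly in the dilated coordinates. We compute Levi forms as Laplacians along $J_0$-holomorphic graphs, on which $\Delta p=-d\log k\cdot dp$ and $\Delta q=d\log k\cdot dq$.

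\emph{The blocks.} Let $w$ be the corrected power $y^2$. By \eqref{super}, $D(k^{-1}*Dw)<0$. Along a graph, $Q=q/w$ therefore satisfies
\[
\Delta Q=\Lambda\cdot dQ+WQ,\qquad\Lambda=d\log k-2\,d\log w,\qquad W>0 .
\]
Where $w=y^2$ we have $(\Delta-\Lambda\cdot d)y^{2a-4}=(2a-4)(a-1)y^{2a-6}\abs{dy}^2$. Taking the correction of $w$ small enough, we get a correction $w'$ of $y^{2a-4}$ with $(\Delta-\Lambda\cdot d)w'>0$.

Near $\cA$ choose a function $r(p)\asymp\dist(p,\cA)$, smooth off $\cA$, with $r\circ F_\pm=\lambda r$ and $\abs{r'}+r\abs{r''}\lesssim1$, and equal to $\abs{p-p_i}$ near each $p_i$. This is possible because the gaps of $\cA$ are scaled copies of finitely many. Let $\Phi$ be smooth and convex, zero on $[0,1/4]$, strictly increasing afterwards, with $\Phi(1)=1$. Put
\[
b=\Phi(r^2w'/\delta_0^2),\qquad X=Q/\epsilon\delta_0,\qquad\psi=b+X^2.
\]
These functions are invariant under $G_\pm$.

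Consider a graph tangent to $\{\psi=1\}$, and let $\xi=dX$ along it. Then $dp/\delta_0=O(\epsilon(1+\abs\xi))$, and tangency gives $2X\xi=-Db+O(\epsilon(1+\abs\xi))$. Hence
\[
\Delta\psi=(\Delta_zb-\Lambda\cdot Db)+2\abs\xi^2+2WX^2+O\bigl(\epsilon(1+\abs\xi^2)\bigr).
\]
The first term is nonnegative, and it is bounded below where $b\ge1/2$. Elsewhere on the level set, $X^2\ge1/2$. So the Levi form is uniformly positive for a fixed small $\epsilon$. Vertical lines are the limiting case $\abs\xi\to\infty$.

\emph{The neck.} It suffices to find positive functions $w_1,w_2$ on $\Sigma$ with
\begin{equation}\label{box}
D(k*Dw_1)<0,\qquad D(k^{-1}*Dw_2)<0,
\end{equation}
which match the domain $\{\psi\le1\}$. Indeed, the computation of $\Delta Q$ shows that \eqref{box} makes the conditions $\abs p\le\delta_0w_1$ and $\abs q\le\delta_0w_2$ strictly convex.

Continue the $n+2$ collars of the first block as cylinders up to $y=100$. Then merge them into one cylinder, by a branched covering to which $y$ extends harmonically. On this surface take $k=y^a$, and let $w_1,w_2$ be the corrected powers $2y^{3/2-a}$ and $\epsilon y^2$. On the cylinders $y\le100$ we impose also $\psi\le1$, with $\epsilon$ small enough for these as well. At $y=2$ the condition on $p$ is inactive. Near $y=100$ it forces $b=0$, so that $\psi\le1$ reduces to the condition on $q$. Do the same for the second block, with the roles of $p$ and $q$ exchanged.

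It remains to join the two free ends by a flat cylinder, with longitudinal coordinate $\tau$. Write $w_1=e^{-u_1}$, $w_2=e^{u_2}$ and $k=e^{u_3}$, as functions of $\tau$. Near both ends the $u_i$ are increasing. For increasing $u_1,u_2$, condition \eqref{box} reads
\[
u_3'>\max\bigl(u_1'-u_1''/u_1',\;u_2'+u_2''/u_2'\bigr).
\]
So we can interpolate the derivatives $u_i'$ between the two ends. By inserting a stretch with $u_1'=u_2'=1$ and $u_3'=3/2$ or $u_3'=3$, we can give $\int(u_3'-u_1'-u_2')\,d\tau$ any value. This matches $u_3-u_1-u_2$ at the second end, and the constants $b_1,b_2$ then match $u_1$ and $u_2$.

The neck is thus chosen independently of $\delta_0$. Take $\delta_0$ small, convexify the defining functions, and smooth the corners by a regularized maximum. Passing to a nearby regular level gives $N$.
\end{proof}

\section{Proof of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:6}

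\subsection{The closed manifold}
Near $\partial N$, where $J$ is smooth, let $\psi$ be a strictly $J$-plurisubharmonic defining function. Write $\omega=d\vartheta$ and $\omega_0=d\vartheta_0$. Adding an exact form to $\vartheta$, we may assume that it is smooth near $\partial N$. Let $\chi$ be a cut-off vanishing near $\partial N$ and equal to $1$ outside a thin collar. Let $\eta=dd^c\Psi(\psi)$, where $\Psi$ is convex and nondecreasing, vanishes outside a slightly larger collar, and is linear with large slope where $\chi\ne1$. For small $\epsilon_1>0$ put
\[
\hat\omega=d(\chi\vartheta)+\eta,\qquad\hat\omega_0=\epsilon_1\,d(\chi\vartheta_0)+\eta .
\]
Both forms tame $J$, so they are symplectic. Moreover $\hat\omega\wedge\hat\omega_0>0$. Where $\chi\neq1$ this holds because $\eta$ dominates. Where $\chi=1$ we have $\omega\wedge\omega_0>0$ and $\eta^2\ge0$, while $\omega\wedge\eta\gtrsim\Psi'$ and $\omega_0\wedge\eta\ge-C\Psi'$.

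Near $\partial N$ the two forms equal a multiple of $dd^c\psi$, whose Liouville field points outwards. So they can be written as $d(e^r\vartheta_c)$, with $\vartheta_c$ a contact form and $r\le0$.

Choose a conformal metric on $N$ for which $\hat\omega_0$ is self-dual, keeping the previous one near $Z$, and redefine $J$ by the self-dual part of $\hat\omega$. Then $J$ is unchanged near $Z$, compatible with $\hat\omega$ and tamed by $\hat\omega_0$. We can arrange that near $\partial N$ it is the usual cylindrical structure, which is compatible with every form $d(f(r)\vartheta_c)$ with $f,f'>0$.

Every contact $3$-manifold has a concave symplectic filling \cite{EH,E}. Attach to $N$ a collar $0\le r\le1$ and such a filling, scaled so that its form is $d(Ce^r\vartheta_c)$ near $r=1$, with $C>1$. Call the result $M$. Extend $J$ cylindrically over the collar and compatibly over the filling.

For $0<\theta\le1$, extend $\theta\hat\omega$ and $\theta\hat\omega_0$ over the collar by the same form $d(f_\theta(r)\vartheta_c)$, with $f_\theta$ increasing from $\theta e^r$ to $Ce^r$. Extend them further by the form of the filling. This gives forms $\omega^\theta$ and $\omega_0^\theta$ on $M$. Put $\Omega=\omega_0^1$. Then $\Omega$ tames $J$, and $[\omega^\theta_0]=[\Omega]$. From now on
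\[
\omega=\omega^\theta,\qquad\sigma=\omega^2,
\]
with $\theta$ to be fixed below.

\subsection{Proof of Theorem \ref{thm:1}}
Off $Z$ we have $\omega-\Omega=d\vartheta_1$, where $\vartheta_1$ satisfies the bounds of Proposition~\ref{pro:2}(4). Let $\chi_\delta$ vanish near $Z$ and equal $1$ at distance $\gtrsim\delta$ from $Z$, with horizontal derivatives $O(1)$ and vertical derivatives $O(1/\delta)$. On the support of $d\chi_\delta$ we have $\abs q\lesssim\delta$, and $p$ lies in a set of measure $O(\delta^{1-\varepsilon})$. Hence $\int\abs{d\chi_\delta}\abs{\vartheta_1}\to0$.

Also $\int\abs{d\chi_\delta\wedge\vartheta_1\wedge\omega}\to0$. The term containing the vertical component of $\omega$ involves only horizontal components of $d\chi_\delta$ and $\vartheta_1$, so it tends to zero by integrability. The other terms are $O(\delta^{-1}\abs q^{-2/5})$, with integral $O(\delta^{3/5-\varepsilon})$.

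By Stokes' theorem, $\omega$ is a closed current in $[\Omega]$, and
\[
\int_M\sigma=[\Omega]^2,\qquad\int_M\omega\wedge\omega'=[\Omega]\cdot[\omega']
\]
for every bounded closed form $\omega'$. With Proposition~\ref{pro:2} this proves (1).

For (2) we use Donaldson's uniqueness argument \cite{D}. Let $\omega'$ be a bounded solution with $[\omega']-[\Omega]\in H^+$. Two $J$-compatible forms with the same square satisfy $(\omega'-\omega)^2\le0$, with equality only where they coincide. But
\[
\int_M(\omega'-\omega)^2=([\omega']-[\Omega])^2\ge0.
\]
So $\omega'=\omega$ almost everywhere, which is impossible since $\omega$ is unbounded.\qed

\subsection{Proof of Theorem \ref{thm:2}}
Fix $H^+$ and a linear choice $\varkappa\mapsto\tilde\varkappa$ of smooth representatives of its classes. By mollifying near $Z$, approximate $J$ and $\sigma$ uniformly by smooth $J^i$ and $\sigma^i$, bounded in $C^{1,\alpha}$ and $C^\alpha$.

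On $N$, interpolate linearly between the unit self-dual forms corresponding to $\hat\omega_0$ and to $J^i$. This gives paths $J^i_\tau$, $0\le\tau\le1$, ending at $J^i$, with $J^i_0$ compatible with $\omega_0^\theta$. They equal $J$ outside $N$, are independent of $\theta$, are bounded in $C^{1,\alpha}$, and are uniformly tamed by $\Omega$. Put $\sigma^i_\tau=(1-\tau)(\omega_0^\theta)^2+\tau\sigma^i$.

Consider smooth closed $J^i_\tau$-compatible forms $\omega'$ with $\omega'^2=\sigma^i_\tau$ and $[\omega']=[\Omega]+\varkappa$, where $\varkappa\in H^+$. For $\tau=0$ there is the solution $\omega_0^\theta$. The set of $\tau$ for which a solution exists is open, by \cite[Proposition~1]{D}.

For any such solution, $(\omega'-\omega_0^\theta)^2\le0$ outside $N$. On $N$ we have $\omega'\wedge\omega_0^\theta>0$, and therefore
\[
\varkappa^2=\int_M(\omega'-\omega_0^\theta)^2\le\int_N\bigl(\sigma^i_\tau+(\omega_0^\theta)^2\bigr)\le C\theta^2 .
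\]
We now fix $\theta$ so small that all the resulting forms $\Omega+\tilde\varkappa$ tame all the $J^i_\tau$ uniformly.

Suppose that all these solutions are bounded in $C^0$, uniformly in $i$ and $\tau$. Along each smooth path, a $C^0$ bound gives $C^\infty$ bounds, by \cite{TWY} (see \cite[Theorem~3.3]{TW1}) applied with the taming form $\Omega+\tilde\varkappa$. So for each $i$ there is a solution at $\tau=1$.

A subsequence of these solutions converges weakly to a bounded closed form $\omega'$, which is $J$-invariant and nonnegative, with class in $[\Omega]+H^+$. Concavity of the square root of the determinant gives $\omega'^2\ge\sigma$. Moreover $\int\omega'^2=[\omega']^2=\lim\int\sigma^i=\int\sigma$. Hence $\omega'^2=\sigma$, contradicting Theorem~\ref{thm:1}(2).

So there is a sequence of these solutions with unbounded $C^0$ norms. Passing to a subsequence along which $\varkappa$ converges, and taking $\Omega+\tilde\varkappa$ as taming forms, we obtain Theorem~\ref{thm:2}.\qed

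\begin{remark}
Along $Z$, the $1$-jet of $J$ and the value of $\sigma$ are those of smooth data. A counterexample to the original conjecture along these lines would require removing the errors \eqref{errors}, \eqref{volerr} and \eqref{neckest} to infinite order. We do not know whether this is possible.
\end{remark}

\end{document}
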